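\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}

\title[Worn stones and backward uniqueness]{Worn stones, flat sides, and backward uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that backward uniqueness fails for the Gauss curvature flow of convex bodies in $\R^3$. More precisely, we construct uncountably many pairwise noncongruent convex bodies whose flows all coincide from a common time on, long before they become extinct. Thus, in Firey's model, the present shape of a worn stone does not determine its past. The main idea is that an almost flat side hardly moves until the rim of the stone reaches it, so that its initial shape acts as a time-dependent boundary control for the rest of the surface. The main difficulties are that this control acts at a point where the equation degenerates, that it is constrained by convexity, and that the merging has to be exact.
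\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A family of convex bodies $\Omega_t\subset\R^3$ evolves by Gauss curvature flow if its boundary moves inwards with speed equal to the Gauss curvature,
\begin{equation}\label{eq_gcf}
\langle\partial_t x,\nu\rangle=-K(x)\qquad\qquad (x\in\partial\Omega_t).
\end{equation}
Here $\nu$ is the outer unit normal. The equation was introduced by Firey \cite{Firey} to describe the wearing of a stone tumbling on a beach.

The forward theory is well understood. By Tso \cite{Tso}, a smooth uniformly convex body stays smooth and uniformly convex until it shrinks to a point. Andrews \cite{Andrews} proved Firey's conjecture that this point is round; see Brendle--Choi--Daskalopoulos \cite{BCD} for higher dimensions. Andrews also showed that every convex body has a unique generalized flow. This flow is of class $C^{1,1}$ at all positive times, and is smooth and uniformly convex at all times close to the extinction time. It need not be smooth earlier, because flat sides persist, as discovered by Hamilton \cite{Hamilton} (see also Chopp--Evans--Ishii \cite{CEI}). The evolution of a flat side is a degenerate free boundary problem, whose regularity theory is due to Daskalopoulos--Hamilton \cite{DH} and Daskalopoulos--Lee \cite{DL}.

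In the present paper, we are concerned with the opposite direction of time.

\subsection{Backward uniqueness}

The basic question is whether a worn stone determines its history.

\begin{question}[backward uniqueness]\label{question}
Suppose that two Gauss curvature flows of convex bodies agree at some time before extinction. Do they have the same initial body?
\end{question}

The answer is yes if both flows are smooth and uniformly convex at all positive times, since such flows are analytic in time (c.f. \cite{Angenent_semiflow}). For other geometric flows of closed manifolds the known answers are positive as well. For smooth solutions, backward uniqueness was proved by Kotschwar \cite{Kotschwar} for the Ricci flow and by Huang \cite{Huang} for the mean curvature flow. For the mean curvature flow it even survives certain singularities. Daniels-Holgate and Hershkovits \cite{DHH} proved it at asymptotically conical singularities, and together with Sz\'ekelyhidi \cite{DHS} they proved a version for the conjugate linearized equation at nondegenerate cylindrical singularities. Failure of uniqueness is known for incomplete pieces of a flow, where one has the freedom to prescribe boundary values as in Tychonoff's example, see e.g. Huang--Zhao \cite{HZ}.

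A convex body has no boundary values that could be prescribed, and to our knowledge Question \ref{question} has remained open for general convex bodies. Our main theorem answers it in the negative.

We write points of $\R^3$ as $(x,z)\in\R^2\times\R$, and call a body \emph{symmetric} if it is invariant under the rotations about the $z$-axis and under $z\mapsto -z$. For $s\geq 0$, let $Q_s$ be the Minkowski sum of the unit ball and the horizontal disc of radius $1+s$. This is a pebble with two flat sides.

\begin{theorem}[failure of backward uniqueness]\label{thm_main}
For every $\eta>0$ there exist $s_0>0$, $T\in(0,\eta)$, and symmetric convex bodies $\Omega^s$, $s\in[0,s_0]$, with the following properties.
\begin{enumerate}
\item[(i)] The equator of $\Omega^s$ has radius $2+s$. In particular, the bodies are pairwise noncongruent.
\item[(ii)] Their Gauss curvature flows satisfy $\Omega^s_t=\Omega^0_t$ for all $t\geq T$.
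\item[(iii)] For $t\in[0,T]$, the body $\Omega^s_t$ has Hausdorff distance at most $\eta$ from $Q_0$.
\end{enumerate}
\end{theorem}

Note that the bodies are not close to extinction when they merge, and that no piece of them breaks off. Starting the flows slightly later, or waiting until they have become smooth, we obtain from the regularity results in \cite{Andrews}:

\begin{corollary}[regular examples]
There are two noncongruent convex bodies of class $C^{1,1}$ whose flows merge before extinction. There is a smooth uniformly convex body that is the time $1$ slice of uncountably many pairwise noncongruent flows.
\end{corollary}

We only treat surfaces and the speed $K$. We do not claim corresponding results in higher dimensions or for other powers of the Gauss curvature.

\subsection{Outline of the proof}

We replace the flat side of $Q_s$ by the graph of $1+b(|x|)$, where $b$ is a tiny concave function. The Gauss curvature of this graph is quadratic in $b$, so to first order it is frozen until it is overrun by the rim. If $R(t)$ is the position of the rim, then the remainder of the surface feels the side only through the number $b(R(t))$. Since $R$ is strictly decreasing, the initial profile $b$ can store a function of time.

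In Section \ref{sec_model}, we construct \emph{model flows} with exactly flat sides. In a suitable variable they solve a smooth uniformly parabolic equation on $S^4$. In particular, they are analytic in time.

In Section \ref{sec_lin}, we prove the linearization theorem (Theorem \ref{thm_lin}). It says that a flow with an almost flat side, which is $\eps$-close to a model flow, solves the linearized equation with Dirichlet value $b(R(t))$ up to errors of size $\eps^{26/25}$. Apart from interior estimates, the proof only uses barriers.

In Section \ref{sec_control}, we prove the boundary control theorem (Theorem \ref{thm_control}). It says that a Dirichlet value acting for a time of order $\ell$ can reduce a solution of the linearized equation by a factor $\lambda$, at a cost of $e^{C/\ell}\lambda^{-N}$. The proof solves the adjoint equation sideways from the degenerate point. This classical device has been used for the heat equation by Jones \cite{Jones} and Martin--Rosier--Rouchon \cite{MRR}. The control is then obtained by duality, as in Lions \cite{Lions}.

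In Section \ref{sec_proof}, we divide the side into infinitely many annuli, which are overrun in finite total time. We give the $j$-th annulus a curvature $\eps_j$ that decays doubly exponentially in $j$. This leaves room for corrections of both signs without destroying convexity. On each annulus we use a correction that improves the distance between the two flows by a power, and we update the model flow. The use of infinitely many shrinking time intervals goes back to Lebeau--Robbiano \cite{LR}. As the corrections all have to be made at time zero and influence each other, we select them simultaneously by a fixed point argument.

\section{Preliminaries}

Throughout, $c>0$ and $C<\infty$ denote numerical constants whose value may change.

\subsection{Generalized solutions}

By \cite{Andrews}, every convex body $\Omega$ has a unique generalized flow $\Omega_t$, which is continuous in $t$ for the Hausdorff distance. It is the limit of the smooth flows of any smooth uniformly convex bodies converging to $\Omega$. The flow is decreasing in time and preserves inclusions, and $\lambda\Omega$ evolves to $\lambda\Omega_{t/\lambda^3}$. In particular, the flow depends continuously on $\Omega$. By approximation, generalized flows can be compared with smooth local barriers.

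\subsection{Symmetric bodies}

The support function of a symmetric body is a function $h(\theta)$ of the angle $\theta\in[0,\pi]$ between the normal and the $z$-axis. All functions of $\theta$ in this paper are even about $\pi/2$, and a prime on them denotes $\partial_\theta$. Set
\begin{equation}
\rho[h]=h''+h,\qquad r[h]=h\sin\theta+h'\cos\theta .
\end{equation}
Then $r$ is the distance to the axis, and the principal radii are $\rho$ and $r/\sin\theta$. Hence \eqref{eq_gcf} becomes
\begin{equation}\label{eq_h}
\partial_t h=-\frac{\sin\theta}{\rho[h]\,r[h]} .
\end{equation}

\subsection{Small perturbations}

We use the following case of Wang's parabolic version \cite{Wang} of Savin's small perturbation theorem \cite{Savin}, combined with Schauder estimates.

\begin{theorem}[small perturbations]\label{thm_small}
Let $F(M,p,V,x,t)$ be continuous and nondecreasing in $M$, with $F(0,0,0,x,t)=0$. Assume that $F_M\geq\delta$ and $\|F\|_{C^2}\leq\delta^{-1}$ on the set $\{|M|+|p|+|V|\leq \delta\}$. Then there is a $\delta'=\delta'(\delta)>0$ such that every solution of $V_t=F(V_{xx},V_x,V,x,t)$ on $(-1,1)\times(-1,0]$ with $|V|\leq\delta'$ has parabolic $C^{2,1/2}$-norm at most $\sup|V|/\delta'$ on $(-\frac12,\frac12)\times(-\frac14,0]$.
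\end{theorem}

\section{Flows with flat sides}\label{sec_model}

\subsection{Model flows}

We look for solutions of \eqref{eq_h} of the form
\begin{equation}
\bar h=1+\bar\phi\sin\theta .
\end{equation}
The corresponding body has flat sides at the heights $\pm1$, of radius $R(t)=\bar\phi(0,t)$. For example, $\bar\phi\equiv1$ gives $Q_0$. Setting $\cD=\sin\theta\,\partial_\theta^2+2\cos\theta\,\partial_\theta$, equation \eqref{eq_h} turns into
\begin{equation}\label{eq_phi}
\partial_t\bar\phi=-\frac1{\rho r},\qquad \rho=1+\cD\bar\phi,\qquad r=\sin\theta+\bar\phi+\bar\phi'\sin\theta\cos\theta .
\end{equation}

Viewing a degenerate equation in one variable as a radial equation in higher dimensions is a familiar device, and here the dimension is four. We identify functions of $\theta$ with $O(4)$-invariant functions on $S^4\subset\R^5$ via $\theta=\frac\pi2(1-x_5)$. Then
\[
\Delta_{S^4}=\theta(\pi-\theta)\partial_\theta^2+2(\pi-2\theta)\partial_\theta .
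\]
Thus $\sin\theta\,\partial_\theta$ is a smooth vector field on $S^4$, and $\cD$ equals $\frac{\sin\theta}{\theta(\pi-\theta)}\Delta_{S^4}$ plus a smooth vector field. Consequently, for $\rho,r>0$, equation \eqref{eq_phi} is a smooth, fully nonlinear parabolic equation on $S^4$. Recall also that the $C^{2k}(S^4)$-norm of an invariant function controls its $C^k([0,\pi])$-norm. We set
\[
\cX=C^{20,1/2}(S^4),\qquad \cH=L^2([0,\tfrac\pi2],\sin\theta\,d\theta).
\]
On the functions we consider, the norm of $\cH$ is equivalent to that of $L^2(S^4)$. Let $\phi^*$ be the solution of \eqref{eq_phi} with $\phi^*(\cdot,0)=1$.

\begin{proposition}[model flows]\label{prop_model}
There exist $T_0,\sigma_0,c_0>0$ with the following property. If $t_0\in[0,T_0]$ and $\phi_0$ is smooth with $\|\phi_0-\phi^*(t_0)\|_{\cX}\leq\sigma_0$, then \eqref{eq_phi} has a solution $\bar\phi$ on $[t_0,2T_0]$ with $\bar\phi(t_0)=\phi_0$, and:
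\begin{enumerate}
\item[(i)] The map $\phi_0\mapsto\bar\phi(t)$ is $C$-Lipschitz in $\cX$.
\item[(ii)] $\bar\phi$ extends holomorphically to $\{|\arg(t-t_0)|<c_0,\ |t-t_0|<T_0/2\}$.
\item[(iii)] For all these real and complex times we have $\|\bar\phi\|_\cX\leq C$ and $|\rho-1|+|r-1-\sin\theta|\leq\frac1{1000}$. In particular, $|\dot R+1|\leq\frac1{100}$.
\item[(iv)] $\bar h=1+\bar\phi\sin\theta$ is the support function of a generalized flow.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the parameter trick from \cite{Angenent_semiflow}. Choose $T_0$ so small that $\phi^*$ satisfies (iii) with room to spare on $[0,3T_0]$. Consider the equation $\partial_t\bar\phi=-\zeta/(\rho r)$ for $\zeta\in\mathbb C$ close to $1$. By Schauder theory on $S^4$, the linearized initial value problem at $(\zeta,\bar\phi)=(1,\phi^*)$ is an isomorphism between parabolic H\"older spaces, uniformly in $t_0$. The holomorphic implicit function theorem gives a solution that depends holomorphically on $(\zeta,\phi_0)$. For real $\zeta$ it is $\bar\phi(t_0+\zeta(t-t_0))$. This yields (i)--(iii).

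For (iv), it suffices to show that smooth uniformly convex symmetric flows that start strictly inside or strictly outside never touch $\bar h$. For $0<\theta<\pi$ this is the maximum principle. At the poles, a smooth support function cannot touch $\bar h$ from above, since $\bar h$ has a convex kink there. It cannot touch from below either, since it decreases in time while $\bar h(0,t)=1$.
\end{proof}

We call any such $\bar h$ a \emph{model flow starting at time $t_0$}.

\subsection{The linearized equation}

The linearization of \eqref{eq_h} at a model flow is $L=\partial_t-\cL$, where $\cL w=Aw''+Bw'+Ew$ and
\begin{equation}
A=\frac{\sin\theta}{\rho^2r},\qquad B=\frac{\sin\theta\cos\theta}{\rho r^2},\qquad E=A+\frac{\sin^2\theta}{\rho r^2}.
\end{equation}
We will work with the two equations
\begin{align}
L(\phi\sin\theta)&=0,\label{eq_lin}\\
\partial_t\Psi+(A\Psi)''-(B\Psi)'+E\Psi&=0 .\label{eq_adj}
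\end{align}
In both, the spatial operator is $(\rho^2r)^{-1}\cD$ plus a multiple of $\sin\theta\,\partial_\theta$ plus a term of order zero. Hence they are uniformly parabolic on $S^4$, forwards and backwards in time, respectively. They satisfy the maximum principle up to a constant factor, as well as the smoothing estimates
\begin{equation}\label{eq_smoothing}
\|\phi(t+\ell)\|_\cX\leq \ell^{-C}\|\phi(t)\|_\cH,\qquad \|\Psi(t-\ell)\|_{C^{10}(S^4)}\leq\ell^{-C}\|\Psi(t)\|_\cH
\end{equation}
for $\ell\leq\frac12$. Moreover, $\langle\phi(t),\Psi(t)\rangle_\cH$ is constant in time.

For a function $W$, write $[W]=|W|+|W'|+|W''|$. If $[W]\leq c$, then the nonlinearity of \eqref{eq_h} at $\bar h+W$ differs from its linearization by at most $C[W]^2\sin\theta$. This gives:

\begin{lemma}[barriers]\label{lem_barrier}
Let $h$ be the support function of a symmetric generalized flow, and let $v=h-\bar h$. Let $W$ be smooth on a closed rectangle in $\{0<\theta<\pi\}$, with $[W]\leq c$. If $LW>C[W]^2\sin\theta$, and $v\leq W$ on the parabolic boundary, then $v\leq W$ on the rectangle. If $LW<-C[W]^2\sin\theta$, the same holds for $v\geq W$.
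\end{lemma}

\section{Flows with almost flat sides}\label{sec_lin}

In this section we fix a model flow $\bar h$ starting at time $t_0$, with $R(t_0)\leq 1$, and a time $t_1\in(t_0,T_0]$. Our aim is to describe nearby flows up to errors that are superlinear in the distance.

\begin{definition}\label{def_pert}
A generalized flow $\{\Omega_t\}_{t\geq0}$ with support function $h$ is an \emph{$\eps$-perturbation of $\bar h$ with profile $b$} if the following holds.
\begin{enumerate}
\item[(a)] $\Omega_0=Q_s\cap\{|z|\leq1+b(|x|)\}$, where $s\in[0,1]$, and $b\in C^1([0,\infty))$ is concave, vanishes near $0$, and satisfies $b(3)\geq-\frac1{10}$.
\item[(b)] $|b'|\leq\eps$ on $[0,R(t_0)]$.
\item[(c)] $|h-\bar h|\leq\eps$ at time $t_0$.
\end{enumerate}
We then set $v=h-\bar h$ and $g(t)=b(R(t))$.
\end{definition}

Note that $b$ is nonpositive and nonincreasing, and that $|g|+|\dot g|\leq C\eps$. Comparing with the rescalings of $\bar h$ by the factors $1\pm C\eps$, we also see that
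\begin{equation}\label{eq_rough}
|v|\leq C\eps\qquad\text{for } t\in[t_0,t_1].
\end{equation}
We always assume that $\eps$ is small enough, and we use the scales
\begin{equation}\label{eq_scales}
\theta_*=\eps^{15/16},\qquad \tau=\eps^{1/20},\qquad\vartheta=\tau^2,\qquad\mu=\eps^{26/25}.
\end{equation}

\subsection{The frozen side}

We first show that the side prescribes a boundary value at the small angle $\theta_*$.

\begin{proposition}[frozen side]\label{prop_frozen}
For $t\in[t_0,t_1]$ we have
\begin{align}
g(t)-C\eps^{17/16}\leq v(\theta,t)&\leq C\eps^{17/16}\qquad\text{for }\theta\leq\theta_*,\label{eq_inner}\\
|v(\theta_*,t)-g(t)|&\leq C\eps^{17/16}.\label{eq_lateral}
\end{align}
\end{proposition}

\begin{proof}
Fix $t$ and write $R=R(t)$. For $p=\tan\theta$, consider the convex function
\[
u(p)=\frac{h(\theta,t)}{\cos\theta}=\max\{p|x|+z\ :\ (x,z)\in\Omega_t\}.
\]
The corresponding function for $\bar h$ is $\bar u(p)=1+Rp+O(p^2)$.

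For the upper bounds, let $\theta\leq\theta_*$ and let $(x,z)$ be a maximizer. Then $|x|$ is a subgradient of $u$ at $p$, so \eqref{eq_rough} gives
\[
|x|\leq \frac{u(p+\sqrt\eps)-u(p)}{\sqrt\eps}\leq R+C\sqrt\eps .
\]
Since $z\leq1$, we obtain the upper bound in \eqref{eq_inner}. Since $\Omega_t\subset\Omega_0$, we even have $z\leq 1+b(|x|)$. If $\theta=\theta_*$, then $p>\eps$, so the function $r\mapsto pr+b(r)$ is increasing on $[0,R]$. As $b$ is nonincreasing, it follows that $u(p)\leq1+Rp+b(R)+Cp\sqrt\eps$. This is the upper bound in \eqref{eq_lateral}.

For the lower bounds, let $\omega=\eps^{1/8}$ and choose $x_1\in\R^2$ with $|x_1|=R-2\omega$. By \eqref{eq_rough}, the body $\Omega_t$ contains the disc $\{|x|\leq R-\omega,\ z=1-C_1\eps\}$ for some numerical $C_1$. Hence so does $\Omega_{t'}$ for every $t'\in[0,t]$. On $B_\omega(x_1)\times[0,t]$ consider
\[
P(x,t')=1+b(R)-C_1\eps\omega^{-2}|x-x_1|^2-4C_1^2\eps^2\omega^{-4}t' .
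\]
The height function $Z$ of the upper boundary of a smooth flow satisfies $\partial_tZ=-(1+|DZ|^2)^{-3/2}\det D^2Z$, and $P$ is a subsolution of this equation. On $\partial B_\omega(x_1)$ we have $P\leq1-C_1\eps$. At $t'=0$ we have $P\leq 1+b(|x|)$, which is the height of $\Omega_0$ because $|x|\leq R\leq1$. Therefore, the height of $\Omega_t$ above $x_1$ is at least $1+b(R)-C\eps^{3/2}$. Thus
\[
u(p)\geq 1+(R-2\omega)p+b(R)-C\eps^{3/2}.
\]
Since $\omega\theta_*=\eps^{17/16}$, this gives both lower bounds.
\end{proof}

\subsection{The linearization theorem}

\begin{theorem}[linearization]\label{thm_lin}
For $t\in[t_0+\tau,t_1]$, the function $v$ is of class $C^2$ in $\theta$ and $C^1$ in $t$ on $[\vartheta,\frac\pi2]$, and
\begin{align}
|Lv|&\leq\mu &&\text{for }\theta\in[\vartheta,\tfrac\pi2],\label{eq_L}\\
|v-g|&\leq\mu(1+\theta/\vartheta)&&\text{for }\theta\in[\theta_*,\tfrac\pi2],\label{eq_mod}\\
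\vartheta|v'|&\leq\mu&&\text{for }\theta=\vartheta.\label{eq_grad}
\end{align}
\end{theorem}

\begin{proof}
Let $\theta_0\in[\frac\vartheta2,\frac\pi2]$ and $\hat t\geq t_0+\frac\tau2$. Set $\varsigma=\vartheta/4$, and consider
\[
V(x,s)=\varsigma^{-2}\,v\Big(\theta_0+\varsigma x,\ \hat t+\frac{\varsigma^2s}{\sin\theta_0}\Big).
\]
By \eqref{eq_rough} we have $|V|\leq C\eps^{4/5}$ on $(-1,1)\times(-1,0]$. The equation for $V$ is
\[
V_s=\frac{\sin\theta}{\sin\theta_0}\left(\frac1{\rho r}-\frac1{(\rho+V_{xx}+\varsigma^2V)(r+\varsigma V_x\cos\theta+\varsigma^2V\sin\theta)}\right).
\]
For a smooth uniformly convex approximation of our flow, the two factors in the last denominator have a positive lower bound. Replacing them by their maximum with this bound, we get an operator as in Theorem \ref{thm_small}, with $\delta$ independent of the approximation. Passing to the limit yields the asserted regularity and $[v]\leq C\eps\vartheta^{-2}$. Hence
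\begin{equation}\label{eq_Lfine}
|Lv|\leq C\eps^{8/5}\qquad\text{for }\theta\in[\tfrac\vartheta2,\tfrac\pi2],\ t\geq t_0+\tfrac\tau2,
\end{equation}
which proves \eqref{eq_L}.

Next, fix $\hat t\in[t_0+\tau,t_1]$. On $[\theta_*,\tau]\times[\hat t-\tau,\hat t]$ consider
\[
W=\Lambda\frac\eps\tau\,\theta\log\frac{e\tau}\theta+C_2\eps\,\frac{\hat t-t}{\tau}+C_2\eps\tau .
\]
By \eqref{eq_rough} and \eqref{eq_lateral}, we can choose a numerical $C_2$ such that $|v-g(\hat t)|\leq W$ on the parabolic boundary whenever $\Lambda\geq C_2$. We have $-AW''\geq c\Lambda\eps/\tau$ and $\partial_tW=-C_2\eps/\tau$, while the lower order terms of $L(g(\hat t)\pm W)$ are $O(\Lambda\eps)$. So for a large numerical $\Lambda$,
\[
\pm L(g(\hat t)\pm W)\geq\eps/\tau .
\]
On the other hand,
\[
[g(\hat t)\pm W]\leq\frac{C\eps}{\tau\theta}\leq C\eps^{1/80},\qquad [g(\hat t)\pm W]^2\sin\theta\leq C\eps^{1/80}\,\frac\eps\tau .
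\]
Thus Lemma \ref{lem_barrier} gives $|v-g(\hat t)|\leq W$ on the whole rectangle. Since $\eps\tau\log\frac1\eps=o(\mu)$, this implies \eqref{eq_mod} for $\theta\leq\tau$. For $\theta\geq\tau$, the estimate \eqref{eq_mod} follows from \eqref{eq_rough}.

Finally, on $[\frac\vartheta2,2\vartheta]\times[\hat t-\vartheta,\hat t]$ the function $f=v-g(\hat t)$ satisfies $|f|\leq W\leq C\eps\tau\log\frac1\eps$. By \eqref{eq_Lfine} it also satisfies $|Lf|\leq C\eps\vartheta$. After rescaling both $\theta$ and $t$ by $\vartheta$, the operator $\vartheta L$ is uniformly parabolic on this rectangle. The interior gradient estimate now yields \eqref{eq_grad}.
\end{proof}

\subsection{Relaxation and Green's formula}

We record two consequences. Fix $t'\in[t_0+\tau,t_1]$. For a continuous function $f(\theta,t)$, let $\phi^f$ be the solution of \eqref{eq_lin} on $[t',t_1]$ whose initial value at time $t'$ equals $f(\theta,t')/\sin\theta$ on $[\vartheta,\frac\pi2]$, and is continuously extended by a constant on $[0,\vartheta]$. Note that $\phi^f$ is linear in $f$.

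Let $\tilde h$ be a second $\eps$-perturbation of $\bar h$, with associated functions $\tilde v$ and $\tilde g$, and set $d=\tilde h-h$.

\begin{corollary}[relaxation]\label{cor_relax}
The following estimates hold for $t\in[t',t_1]$.
\begin{enumerate}
\item[(i)] If $|g|\leq g_0$ on $[t',t_1]$, then $\vartheta|\phi^v|+|v-\phi^v\sin\theta|\leq C(\mu+g_0)$ on $[0,\frac\pi2]$.
\item[(ii)] If $\tilde g=g$ on $[t',t_1]$, then $\vartheta|\phi^d|\leq C\mu$ on $[0,\frac\pi2]$, and $|d-\phi^d\sin\theta|\leq C\mu$ on $[\theta_*,\frac\pi2]$.
\end{enumerate}
\end{corollary}

\begin{proof}
By \eqref{eq_mod} we have $\vartheta|\phi^v|\leq C(\mu+g_0)$ at time $t'$, and by the maximum principle this persists. Together with \eqref{eq_inner} and \eqref{eq_mod}, this proves (i) for $\theta\leq\vartheta$. On $[\vartheta,\pi-\vartheta]$ the function $v-\phi^v\sin\theta$ vanishes at time $t'$, so (i) follows there from \eqref{eq_L} and the maximum principle. The proof of (ii) is the same, using that \eqref{eq_mod} for $v$ and $\tilde v$ gives $|d|\leq2\mu(1+\theta/\vartheta)$ on $[\theta_*,\frac\pi2]$.
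\end{proof}

\begin{corollary}[Green's formula]\label{cor_green}
Let $a\in[t_0+\tau,t']$, and let $\Psi$ solve \eqref{eq_adj} on $[a,t']$ with $|\Psi|+|\Psi'|\leq1$. Set $k(t)=A'(0,t)=(\rho^2r)^{-1}(0,t)$. If $\tilde g=g$ on $[t',t_1]$, then
\[
\langle\phi^d(t'),\Psi(t')\rangle_\cH=\int_0^{\pi/2}d(\theta,a)\Psi(\theta,a)\,d\theta+\int_a^{t'}k\,(\tilde g-g)\,\Psi(0,t)\,dt+O(\mu).
\]
\end{corollary}

\begin{proof}
We integrate by parts. There are no boundary terms at $\pi/2$ by symmetry, so
\[
\frac{d}{dt}\int_\vartheta^{\pi/2}d\,\Psi\,d\theta=\int_\vartheta^{\pi/2}\Psi\,Ld\;d\theta+\Big((A\Psi)'d-A\Psi d'-B\Psi d\Big)\Big|_{\theta=\vartheta}.
\]
By Theorem \ref{thm_lin}, and since $\eps\vartheta\leq\mu$, the right hand side equals $k(\tilde g-g)\Psi(0,t)+O(\mu)$. The contributions of $[0,\vartheta]$ at the times $a$ and $t'$ are $O(\mu)$, by \eqref{eq_rough} and Corollary \ref{cor_relax}(ii).
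\end{proof}

\section{Boundary control}\label{sec_control}

In this section we study the linear problem. Fix a model flow starting at time $t_0$, a small number $\ell>0$, and a time $a\in[t_0,t_0+0.1\ell]$. For $\psi\in\cH$, let $\Psi$ be the solution of \eqref{eq_adj} with
\begin{equation}\label{eq_final}
\Psi(t_0+0.7\ell)=\psi .
\end{equation}
Let $D_\varrho\subset\mathbb C$ be the disc of radius $\varrho$ centered at $t_c=t_0+0.35\ell$.

By Proposition \ref{prop_model}(ii), the coefficients of \eqref{eq_adj} are holomorphic in a sector. We first apply \eqref{eq_smoothing}, and then solve \eqref{eq_adj} along the complex segments $t_0+0.6\ell-\zeta s$ with $\zeta$ close to $1$. As in the proof of Proposition \ref{prop_model}, we find a numerical $c_1\in(0,\frac1{100})$ such that, with $\varrho=c_1\ell$, the function $\Psi$ extends holomorphically to $D_{4\varrho}$, and
\begin{equation}\label{eq_hol}
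|\Psi|+|\Psi'|+|\Psi''|\leq\ell^{-C}\|\psi\|_\cH\qquad\text{for }t\in D_{4\varrho}\cup[t_0,t_0+0.6\ell].
\end{equation}
Let $J=(t_c-\varrho,t_c+\varrho)$, and equip $H^3_0(J)$ with the norm $\|\partial_t^3\beta\|_{L^2}$. We define bounded operators $S:L^1(0,\frac\pi2)\to\cH$ and $\cR:H^3_0(J)\to\cH$ by
\begin{equation}
\langle Sf,\psi\rangle_\cH=\int_0^{\pi/2}f\,\Psi(\theta,a)\,d\theta,\qquad
\langle\cR\beta,\psi\rangle_\cH=\int_Jk\,\beta\,\Psi(0,t)\,dt .
\end{equation}

\begin{theorem}[boundary control]\label{thm_control}
There is a numerical constant $N\geq1$ such that for each $\lambda\in(0,1)$ there exists a linear map $\mathcal B:L^1(0,\frac\pi2)\to H^3_0(J)$ with
\begin{equation}
\|\mathcal Bf\|_{H^3_0}\leq e^{C/\ell}\lambda^{-N}\|f\|_{L^1},\qquad\|Sf+\cR\mathcal Bf\|_\cH\leq2\lambda\|f\|_{L^1}.
\end{equation}
\end{theorem}

The key step is to recover $\Psi$ from its values at the pole.

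\begin{lemma}[sideways estimate]\label{lem_side}
We have $\sup_\theta|\Psi(\theta,t_c)|\leq e^{C/\ell}\sup_{D_{2\varrho}}|\Psi(0,\cdot)|$.
\end{lemma}

\begin{proof}
Let $P=\theta\Psi'$. Multiplying \eqref{eq_adj} by $\theta/A$ and using $\theta(2A'-B)/A=2+O(\theta)$, we obtain
\[
\theta\Psi''+2\Psi'=G(\Psi,P):=e_0\,\partial_t\Psi+e_1P+e_2\Psi\qquad\text{on }[0,\tfrac\pi2]\times D_{4\varrho},
\]
where the $e_i$ are bounded and holomorphic in $t$. Equivalently, $U=(\Psi,P)$ satisfies $U=U_0+\mathcal TU$. Here $U_0=(\Psi(0,t),0)$, and $\mathcal TU=(\hat\Psi,\hat P)$ is defined by
\[
\hat P(\theta)=\frac1\theta\int_0^\theta s\,G(U)\,ds,\qquad\hat\Psi(\theta)=\int_0^\theta\frac{\hat P(s)}s\,ds .
\]

Suppose that both components of some pair, holomorphic in $t$, are bounded by $M_0$ on $[0,\frac\pi2]\times D_{2\varrho}$. Fix $n\geq1$, and denote the $i$-th iterate of this pair under $\mathcal T$ by $(\Psi_i,P_i)$. We claim that for $i\leq n$,
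\[
|\Psi_i|\leq\frac{M_i\theta^i}{i+1},\qquad|P_i|\leq M_i\theta^i\qquad\text{on }D_{(2-i/n)\varrho},
\]
where $M_{i+1}=CnM_i/(\varrho(i+1)^2)$. Indeed, if this holds for some $i<n$, then Cauchy's estimate gives
\[
|G(\Psi_i,P_i)|\leq\frac{CnM_i\theta^i}{\varrho(i+1)}
\]
on the next disc. The two integrations gain the factors $\theta/(i+2)$ and $\theta/((i+1)(i+2))$, respectively, which proves the claim.

Hence, on $D_\varrho$ the $n$-th iterate is bounded by
\[
M_0\frac{(Cn/\varrho)^n}{(n!)^2}\leq M_0\frac{(C'/\varrho)^n}{n!}.
\]
Applied to $U$, this shows $\mathcal T^nU\to0$, so that $U=\sum_n\mathcal T^nU_0$. Applied to $U_0$, it gives the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_control}]
We first note a consequence of the two-constants theorem. Suppose $F$ is holomorphic with $|F|\leq1$ on the disc of radius $4$, and $|\int F\beta|\leq X$ for all $\beta$ in the unit ball of $H_0^3(-1,1)$. Testing with mollifiers of width $\sigma$ gives $|F|\leq C(X\sigma^{-7/2}+\sigma)$ on $[-\frac12,\frac12]$, so $|F|\leq CX^{2/9}$ there. Therefore $|F|\leq CX^\varpi$ on the disc of radius $2$, for a numerical $\varpi\in(0,\frac12]$.

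We apply this, after scaling, to the function $k(t)\Psi(0,t)$, using \eqref{eq_hol} and $|k|\geq\frac12$. Combined with Lemma \ref{lem_side} and the maximum principle on $[a,t_c]$, it yields
\[
\sup_\theta|\Psi(\theta,a)|\leq e^{C/\ell}\|\cR^*\psi\|^\varpi\|\psi\|^{1-\varpi}.
\]
Let $N=(1-\varpi)/\varpi$. By Young's inequality,
\begin{equation}\label{eq_obs}
\sup_\theta|\Psi(\theta,a)|\leq\Gamma\big(\|\cR^*\psi\|+\sigma\|\psi\|\big),\qquad\Gamma=e^{C/\ell}\lambda^{-N},\quad\sigma=\lambda/\Gamma .
\end{equation}

Given $f$, set $\psi=(\cR\cR^*+\sigma^2)^{-1}Sf$ and $\mathcal Bf=-\cR^*\psi$. Then \eqref{eq_obs} gives
\[
\|\cR^*\psi\|^2+\sigma^2\|\psi\|^2=\langle Sf,\psi\rangle\leq\Gamma\|f\|_{L^1}\big(\|\cR^*\psi\|+\sigma\|\psi\|\big).
\]
Thus $\|\cR^*\psi\|+\sigma\|\psi\|\leq2\Gamma\|f\|_{L^1}$. Since $Sf+\cR\mathcal Bf=\sigma^2\psi$, both estimates follow.
\end{proof}

\section{Proof of the main theorem}\label{sec_proof}

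\subsection{Choice of the profiles}

Let $N$ be as in Theorem \ref{thm_control}, set $\kappa=1/(200N)$, and let $j_0$ be a large integer. For $j\geq j_0$ we define
\begin{equation}
\eps_j=\exp\big(-(1+\kappa)^j\big),\qquad r_j=1-\frac1{j_0}+\frac1j,\qquad\ell_j=r_j-r_{j+1}=\frac1{j(j+1)} .
\end{equation}
We write $\theta_{*,j},\tau_j,\vartheta_j,\mu_j$ for the scales \eqref{eq_scales} with $\eps=\eps_j$. Observe that
\begin{equation}\label{eq_const}
\eps_{j+1}=\eps_j^{1+\kappa},\qquad e^{C/\ell_j}=\eps_j^{-o(1)}\quad\text{as }j\to\infty .
\end{equation}
All estimates below hold once $j_0$ is large enough.

Choose continuous functions $\chi_j:\R\to[0,1]$ that are supported in $[r_j-0.5\ell_j,\,r_j-0.2\ell_j]$ and equal to $1$ on $[r_j-0.4\ell_j,\,r_j-0.3\ell_j]$. Let $b$ be the function that vanishes near $0$ and satisfies
\begin{equation}
b''=-\sum_{j\geq j_0}\eps_j\chi_j .
\end{equation}
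We call $\tilde b=b+\sum_jb_j$ \emph{admissible} if each $b_j$ is a $C^2$-function supported in $[r_j-0.4\ell_j,\,r_j-0.3\ell_j]$ with $|b_j''|\leq\eps_j$. In particular, $b$ itself is admissible. Every admissible $\tilde b$ is concave, and satisfies $|\tilde b'|\leq\eps_{j_0}\ell_{j_0}$ everywhere and
\begin{equation}\label{eq_bsmall}
|\tilde b|,\,|\tilde b'|\leq\eps_{j+1}\ell_{j+1}\qquad\text{on }[0,r_j-0.5\ell_j]\qquad(j\geq j_0).
\end{equation}

Let $s_0=\eps_{j_0}^2$. Our first body is
\begin{equation}
\Omega^0=Q_0\cap\{|z|\leq1+b(|x|)\},
\end{equation}
and we denote the support function of its flow by $h$. For $s\in(0,s_0]$, the body $\Omega^s$ will be of the form
\begin{equation}\label{eq_second}
Q_s\cap\{|z|\leq1+\tilde b(|x|)\}
\end{equation}
with $\tilde b$ admissible. At time $0$, the support functions of all these bodies differ from that of $Q_0$ by at most $C\eps_{j_0}\ell_{j_0}\leq\eps_{j_0}$.

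\subsection{Tracking the first flow}

We now approximate $h$ by better and better model flows.

\begin{proposition}[tracking]\label{prop_track}
There are times $0=t_{j_0}<t_{j_0+1}<\dots$ with $0.98\ell_j\leq t_{j+1}-t_j\leq1.02\ell_j$, and model flows $\bar h_j=1+\bar\phi_j\sin\theta$ starting at time $t_j$, such that
\begin{equation}\label{eq_track}
|h-\bar h_j|\leq\eps_j\ \text{ at time }t_j,\qquad|R_j(t_j)-r_j|\leq\ell_j/1000,\qquad R_j(t_j)\leq1 .
\end{equation}
Moreover, let $v_j=h-\bar h_j$, and let $\phi^{v_j}$ be defined as in Section \ref{sec_lin}, using $\bar h_j$, $\eps_j$ and $t'=t_j+0.6\ell_j$. Then
\begin{equation}\label{eq_update}
\bar\phi_{j+1}(t_{j+1})=\bar\phi_j(t_{j+1})+\phi^{v_j}(t_{j+1}).
\end{equation}
\end{proposition}

\begin{proof}
We start with $\bar\phi_{j_0}=\phi^*$. Suppose that $\bar h_j$ has been constructed. By \eqref{eq_bsmall} and \eqref{eq_track}, the flow $h$ is an $\eps_j$-perturbation of $\bar h_j$, which we consider on
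\[
I_j=[t_j,t_j+1.1\ell_j].
\]
Define $t_{j+1}$ by $R_j(t_{j+1})=r_{j+1}$. Since $|\dot R_j+1|\leq\frac1{100}$, this time lies in the asserted range, and
\begin{equation}\label{eq_quiet}
r_j-1.12\ell_j\leq R_j(t)\leq r_j-0.59\ell_j\qquad\text{for }t\in I_j':=[t_j+0.6\ell_j,\,t_j+1.1\ell_j].
\end{equation}
By \eqref{eq_bsmall}, Corollary \ref{cor_relax}(i) applies on $I_j'$ with $g_0=\eps_{j+1}\ell_{j+1}$. It gives $|\phi^{v_j}|\leq C\eps_j^{9/10}$ and
\begin{equation}\label{eq_improved}
|v_j-\phi^{v_j}\sin\theta|\leq C(\mu_j+\eps_{j+1}\ell_{j+1})\leq\tfrac12\eps_{j+1}\qquad\text{on }I_j'.
\end{equation}
By \eqref{eq_smoothing} we get $\|\phi^{v_j}(t_{j+1})\|_\cX\leq\eps_j^{1/2}$.

We define $\bar\phi_{j+1}(t_{j+1})$ by \eqref{eq_update}. By Proposition \ref{prop_model}(i), its distance from $\phi^*(t_{j+1})$ in $\cX$ is at most $C\sum_{i\geq j_0}\eps_i^{1/2}\leq\sigma_0$. So it starts a model flow. The first estimate in \eqref{eq_track} for $j+1$ follows from \eqref{eq_improved}, and the other two follow from $|R_{j+1}(t_{j+1})-r_{j+1}|\leq\eps_j^{1/2}$.
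\end{proof}

Set $T=\lim_{j\to\infty}t_j\leq1.02/j_0$. The times $t_j$ and the model flows $\bar h_j$ depend only on $\Omega^0$, and are fixed from now on.

\subsection{Choice of the controls}

For each $j$, we apply Theorem \ref{thm_control} to the model flow $\bar h_j$, with
\[
\ell=\ell_j,\qquad a=a_j:=t_j+\tau_j,\qquad\lambda=\lambda_j:=\eps_j^{1/(100N)} .
\]
We denote the resulting objects by $J_j,S_j,\cR_j,\mathcal B_j$. Let $\mathcal K_j$ be the closed ball of radius $\eps_j^{201/200}$ in $H^3_0(J_j)$. For $\beta_j\in\mathcal K_j$, we define $b_j$ by
\begin{equation}
b_j(R_j(t))=\beta_j(t)\qquad(t\in J_j),
\end{equation}
and extend it by zero. By \eqref{eq_track}, the set $R_j(J_j)$ lies in $[r_j-0.4\ell_j,\,r_j-0.3\ell_j]$, and we have $|b_j''|\leq C\eps_j^{201/200}\leq\eps_j$. Hence every $\beta=(\beta_j)\in\mathcal K:=\prod_j\mathcal K_j$ defines an admissible profile $\tilde b$.

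Fix $s\in(0,s_0]$. Let $\tilde h^\beta$ be the support function of the flow of the body \eqref{eq_second}, and let $d^\beta=\tilde h^\beta-h$. Denoting the radial projection onto $\mathcal K_j$ by $\Pi_j$, we define
\[
\Phi:\mathcal K\to\mathcal K,\qquad\Phi(\beta)_j=\Pi_j\,\mathcal B_j\big(d^\beta(\cdot,a_j)\big).
\]
With the product of the weak topologies, $\mathcal K$ is convex, compact and metrizable. If $\beta$ converges in this topology, then the profiles converge uniformly, and hence so do the functions $d^\beta(\cdot,a_j)$. Thus $\Phi$ is continuous, and by the Schauder--Tychonoff theorem it has a fixed point $\beta$.

We let $\Omega^s$ be the corresponding body, and drop the superscript $\beta$.

\subsection{Merging}

\begin{proposition}[merging]\label{prop_merge}
For all $j\geq j_0$ we have
\begin{equation}\label{eq_merge}
|\tilde h-\bar h_j|\leq\eps_j\ \text{ at time }t_j,\qquad\|d(\cdot,a_j)\|_{L^1(0,\pi/2)}\leq\eps_j^{51/50}.
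\end{equation}
\end{proposition}

\begin{proof}
We argue by induction. Let first $j=j_0$, and drop the index. The first inequality has already been observed. For the second, let $w$ be either $h-\bar h$ or $\tilde h-\bar h$. The point of $Q_s$ with normal angle $\theta$ has height $\cos\theta$, so it is not cut off in \eqref{eq_second} if $2\sqrt\eps\leq\theta\leq\frac\pi2$. Hence $|w(\theta,0)|\leq\eps^2$ for these angles. On $[\theta_*,\pi-\theta_*]\times[0,\tau]$ consider
\[
W=\Lambda e^{\Lambda t/\tau}\big(\eps\,e^{-\sin\theta/\sqrt\tau}+\eps^2\big).
\]
We have $[W]+|\cL W|\leq CW/\tau$ with $C$ independent of $\Lambda$. For a large numerical $\Lambda$, it follows that $LW\geq W/\tau$, and by \eqref{eq_rough} that $|w|\leq W$ on the parabolic boundary. Since $[W]^2=o(W/\tau)$, Lemma \ref{lem_barrier} gives $|w|\leq W$. Together with \eqref{eq_rough} for $\theta\leq\theta_*$, we obtain
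\[
\|w(\cdot,\tau)\|_{L^1}\leq C\eps\sqrt\tau=C\eps^{41/40},
\]
which proves \eqref{eq_merge} for $j=j_0$.

Now assume \eqref{eq_merge} for some $j$. By Theorem \ref{thm_control} and \eqref{eq_const},
\[
\|\mathcal B_jd(\cdot,a_j)\|_{H_0^3}\leq e^{C/\ell_j}\eps_j^{-1/100}\eps_j^{51/50}\leq\eps_j^{201/200}.
\]
So the projection $\Pi_j$ is inactive, and $\beta_j=\mathcal B_jd(\cdot,a_j)$. Consequently,
\begin{equation}\label{eq_residual}
\|S_jd(\cdot,a_j)+\cR_j\beta_j\|_\cH\leq2\lambda_j\eps_j^{51/50}.
\end{equation}

Both $h$ and $\tilde h$ are $\eps_j$-perturbations of $\bar h_j$ on $I_j$. By \eqref{eq_track} and \eqref{eq_quiet}, the set $R_j(I_j)$ does not meet the support of any $b_i$ with $i\neq j$. Hence $\tilde g-g=\beta_j$ on $I_j$, and in particular $\tilde g=g$ on $I_j'$.

Let $\psi\in\cH$, and let $\Psi$ be as in \eqref{eq_final}. Recall that $\langle\phi^d,\Psi\rangle_\cH$ is constant in time. Thus Corollary \ref{cor_green}, with $t'=t_j+0.6\ell_j$, and the bound \eqref{eq_hol} give
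\[
\langle\phi^d(t_j+0.7\ell_j),\psi\rangle_\cH=\langle S_jd(\cdot,a_j)+\cR_j\beta_j,\psi\rangle_\cH+O(\ell_j^{-C}\mu_j)\|\psi\|_\cH .
\]
Using \eqref{eq_residual} and \eqref{eq_smoothing}, we infer that for $t\in[t_j+0.8\ell_j,\,t_j+1.1\ell_j]$,
\begin{equation}\label{eq_phid}
|\phi^d|\leq\ell_j^{-C}\Big(\eps_j^{\frac{51}{50}+\frac1{100N}}+\eps_j^{\frac{26}{25}}\Big)=o\big(\eps_{j+1}^{51/50}\big).
\end{equation}
In the last step we used \eqref{eq_const} and
\[
\tfrac{51}{50}(1+\kappa)<\tfrac{51}{50}+\tfrac1{100N}<\tfrac{26}{25}.
\]
Note that both $t_{j+1}$ and $a_{j+1}$ lie in the time interval of \eqref{eq_phid}.

By Corollary \ref{cor_relax}(ii) and \eqref{eq_rough},
\[
\|d(\cdot,a_{j+1})\|_{L^1}\leq C\big(\sup|\phi^d(\cdot,a_{j+1})|+\mu_j+\eps_j\theta_{*,j}\big)\leq\eps_{j+1}^{51/50}.
\]
Finally, the estimate \eqref{eq_improved} also holds for $\tilde v_j=\tilde h-\bar h_j$, by the same proof. Since $\phi^{\tilde v_j}=\phi^{v_j}+\phi^d$, we conclude from \eqref{eq_update} and \eqref{eq_phid} that at time $t_{j+1}$,
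\[
|\tilde h-\bar h_{j+1}|\leq|\tilde v_j-\phi^{\tilde v_j}\sin\theta|+|\phi^d|\leq\eps_{j+1}.
\]
This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
By \eqref{eq_track} and \eqref{eq_merge} we have $|\tilde h-h|\leq2\eps_j$ at time $t_j$. Letting $j\to\infty$ and using continuity in time, we get $\Omega^s_T=\Omega^0_T$. By forward uniqueness, the two flows agree from then on. This proves (ii).

The intersection in \eqref{eq_second} does not affect the equator of $Q_s$, which has radius $2+s$. The diameter of $\Omega^s$ is therefore $4+2s$, and (i) follows. Finally, by \eqref{eq_rough} all our flows stay $C\eps_{j_0}$-close to the model flow of $Q_0$ on $[0,T]$, and $T\leq1.02/j_0$. So $T<\eta$ and (iii) hold once $j_0$ is large enough.
\end{proof}

\begin{thebibliography}{MRR14}

\bibitem[And99]{Andrews} B.~Andrews, \emph{Gauss curvature flow: the fate of the rolling stones}, Invent. Math. 138 (1999), 151--161.

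\bibitem[Ang90]{Angenent_semiflow} S.~Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990), 91--107.

\bibitem[BCD17]{BCD} S.~Brendle, K.~Choi, and P.~Daskalopoulos, \emph{Asymptotic behavior of flows by powers of the Gaussian curvature}, Acta Math. 219 (2017), 1--16.

\bibitem[CEI99]{CEI} D.~Chopp, L.~C.~Evans, and H.~Ishii, \emph{Waiting time effects for Gauss curvature flows}, Indiana Univ. Math. J. 48 (1999), 311--334.

\bibitem[DH99]{DH} P.~Daskalopoulos and R.~Hamilton, \emph{The free boundary in the Gauss curvature flow with flat sides}, J. Reine Angew. Math. 510 (1999), 187--227.

\bibitem[DHH25]{DHH} J.~M.~Daniels-Holgate and O.~Hershkovits, \emph{Backwards uniqueness for mean curvature flow with asymptotically conical singularities}, arXiv:2507.16805.

\bibitem[DHS26]{DHS} J.~M.~Daniels-Holgate, O.~Hershkovits, and G.~Sz\'ekelyhidi, \emph{Generic mean curvature flow has finitely many singularities}, arXiv:2610.12763.

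\bibitem[DL04]{DL} P.~Daskalopoulos and K.-A.~Lee, \emph{Worn stones with flat sides all time regularity of the interface}, Invent. Math. 156 (2004), 445--493.

\bibitem[Fir74]{Firey} W.~J.~Firey, \emph{Shapes of worn stones}, Mathematika 21 (1974), 1--11.

\bibitem[Ham94]{Hamilton} R.~Hamilton, \emph{Worn stones with flat sides}, Discourses Math. Appl. 3 (1994), 69--78.

\bibitem[Hua19]{Huang} H.~Huang, \emph{Backwards uniqueness of the mean curvature flow}, Geom. Dedicata 203 (2019), 67--71.

\bibitem[HZ25]{HZ} Y.~Huang and X.~Zhao, \emph{On the rate of convergence of cylindrical singularity in mean curvature flow}, arXiv:2510.23499.

\bibitem[Jon77]{Jones} B.~F.~Jones, Jr., \emph{A fundamental solution for the heat equation which is supported in a strip}, J. Math. Anal. Appl. 60 (1977), 314--324.

\bibitem[Kot10]{Kotschwar} B.~Kotschwar, \emph{Backwards uniqueness for the Ricci flow}, Int. Math. Res. Not. IMRN (2010), 4064--4097.

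\bibitem[Lio88]{Lions} J.-L.~Lions, \emph{Exact controllability, stabilization and perturbations for distributed systems}, SIAM Rev. 30 (1988), 1--68.

\bibitem[LR95]{LR} G.~Lebeau and L.~Robbiano, \emph{Contr\^ole exact de l'\'equation de la chaleur}, Comm. Partial Differential Equations 20 (1995), 335--356.

\bibitem[MRR14]{MRR} P.~Martin, L.~Rosier, and P.~Rouchon, \emph{Null controllability of the heat equation using flatness}, Automatica 50 (2014), 3067--3076.

\bibitem[Sav07]{Savin} O.~Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007), 557--578.

\bibitem[Tso85]{Tso} K.~Tso, \emph{Deforming a hypersurface by its Gauss--Kronecker curvature}, Comm. Pure Appl. Math. 38 (1985), 867--882.

\bibitem[Wan13]{Wang} Y.~Wang, \emph{Small perturbation solutions for parabolic equations}, Indiana Univ. Math. J. 62 (2013), 671--697.

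\end{thebibliography}

\end{document}
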